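# A 1/2-Approximation for Weighted Stochastic Matching with Timeouts on General Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study stochastic matching with timeouts, where the edges of a weighted graph are probed one at a time, a successful probe must be added to the matching, and each vertex tolerates a limited number of probes. When all weights are equal, the greedy algorithm has been known since 2011 to earn half of the optimum. For arbitrary weights on general graphs, the best-known ratio is 0.395, or 0.31 if vertices of patience one are allowed. We give a deterministic polynomial-time algorithm that earns at least 1/2 of the optimum for all weights and all patience levels. On hypergraphs of rank $K$, the same algorithm earns $1/K$ of the optimum, which is asymptotically the best possible relative to our LP. The algorithm builds on the idea of trying low-probability options first. We show that a suitable version of this order lets all vertices respect their timeouts simultaneously, at no cost in the guarantee.

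## 1. Introduction

In the stochastic matching problem, a platform wants to pair up its users, but learns whether two users are compatible only by testing them. In a kidney exchange the test is a crossmatch, and in online dating it is a date. A successful test commits the pair, and each user *times out* after a limited number of tests. The model is due to Chen et al. (2009). Bansal et al. (2012) extended it so that different pairs can yield different rewards.

Two special cases admit a simple 1/2-approximation. If all rewards are equal, one can probe greedily by success probability (Adamczyk 2011). If there are no timeouts, one can probe greedily by reward. When rewards and timeouts are both present, neither rule works. A sequence of LP-rounding algorithms has raised the ratio on general graphs from 0.25 to 0.395, leaving open whether the full problem admits the ratio of 1/2 that greedy attains in these special cases. In this work we show that it does.

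### 1.1 Contributions

Our main result is a deterministic 1/2-approximation for arbitrary graphs, rewards and patience levels. The policy makes one pass through a precomputed list of probes, skipping those that have become blocked. Table 1 compares it with earlier guarantees.

**Table 1.** Approximation ratios for weighted stochastic matching with timeouts on general graphs. The restriction to patience at least 2 is pointed out by Derakhshan et al. (2026).

| Source | Ratio | Patience levels |
|---|---|---|
| Bansal et al. (2012) | 0.25 | arbitrary |
| Adamczyk et al. (2015) | 0.269 | arbitrary |
| Baveja et al. (2018) | 0.31 | arbitrary |
| Brubach et al. (2024) | 0.382 | at least 2 |
| Pollner et al. (2022) | 0.395 | at least 2 |
| Theorem 1 | **0.5** | arbitrary |

Our starting point is an idea of Fata et al. (2019). For an online bipartite problem, they bias the order of the offers made to a customer toward items with low purchase probabilities, and then attenuate so that every item receives the same fraction of its LP value.

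To see why such an order helps with timeouts, consider a vertex of patience 2. Suppose the LP assigns it one unit of probes with probability near 0 and one unit with probability near 1. If the first group goes first, we can reserve one probe for each group, and each edge competes only with its own group. In the opposite order, the low-probability edges compete with both groups.

Sorting by probability is also consistent across vertices, which matters in a general graph. It is not sufficient by itself, because an edge that the LP probes almost surely may have to come early. We prove a structural lemma for the single-vertex problem that identifies these exceptions, and we show that it suffices to accommodate each one at a single endpoint.

The argument extends to hypergraphs of rank $K$, with ratio $1/K$ (Theorem 2). By comparison, treating the timeouts as $K$ additional constraints in the stochastic set packing results of Bansal et al. (2012) gives roughly $1/(2K)$.

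### 1.2 Comparison to Related Literature

Better ratios are known for restricted instances, and we do not improve them. Derakhshan et al. (2026) obtain 0.58 on bipartite graphs. MacRury and Ma (2024) obtain 0.535 on general graphs without timeouts.

Our relaxation is a configuration LP of the kind used by Brubach et al. (2019), Borodin et al. (2021) and Derakhshan et al. (2026). Those works place configuration constraints on one side of a bipartite graph. We place them at every vertex, in the spirit of the LPs of Costello et al. (2012) and Gamlath et al. (2019) for the problem without timeouts. The single-vertex dynamic program is from Purohit et al. (2019), and related structural results for that problem go back to Chade and Smith (2006).

Splitting a vertex into slots along a sorted order is reminiscent of Shmoys and Tardos (1993). Our notion of load comes from attenuation and exact-selection arguments (Brubach et al. 2017, Ezra et al. 2022). To obtain a deterministic policy, we replace attenuation with the fractional local-ratio method of Bar-Yehuda et al. (2006), which Chan and Lau (2012) applied to deterministic hypergraph matching.

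## 2. Problem Description

We are given a graph $G=(V,E)$ with $V=\{1,\ldots,n\}$. Let $\delta(v)$ be the set of edges incident to $v$. Each edge $e$ has a rational reward $r_e\ge0$ and is *active* independently with rational probability $p_e\in(0,1]$. Each vertex $v$ has a positive integer *patience level* $\ell_v$, which we may assume is at most $|E|$.

A policy probes edges one at a time. It may probe $e$ if $e$ has not been probed before and each endpoint $v$ is unmatched and has taken part in fewer than $\ell_v$ probes. If $e$ is active, it joins the matching and earns $r_e$.

Let $\mathsf{OPT}$ be the expected reward of the best adaptive policy. A polynomial-time algorithm is a *$c$-approximation* if its expected reward satisfies $\mathbb E[\mathsf{ALG}]\ge c\cdot\mathsf{OPT}$ on every instance.

## 3. Result for General Graphs

A *list* at $v$ is a sequence $\sigma$ of at most $\ell_v$ distinct edges of $\delta(v)$. If we probe along $\sigma$ until the first success, then $e\in\sigma$ is probed with probability

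$$\rho_e(\sigma)=\prod_{f\text{ before }e\text{ in }\sigma}(1-p_f).$$

Set $\rho_e(\sigma)=0$ for $e\notin\sigma$. Let $P_v$ be the set of nonnegative vectors $(x_e)_{e\in\delta(v)}$ for which some random list $\sigma$ at $v$ satisfies $x_e\le\mathbb E[\rho_e(\sigma)]$ for all $e\in\delta(v)$. Our benchmark is

$$\mathsf{LP}=\max\Big\{\sum_{e\in E}r_ep_ex_e:\ (x_e)_{e\in\delta(v)}\in P_v\ \text{ for all }v\in V\Big\}.\tag{1}$$

Section 5 shows how to solve (1). The following lemma is proved in Appendix A.

**Lemma 1.** $\mathsf{OPT}\le\mathsf{LP}$.

**Theorem 1.** *There is a deterministic polynomial-time algorithm for weighted stochastic matching with timeouts on general graphs with $\mathbb E[\mathsf{ALG}]\ge\frac12\mathsf{LP}\ge\frac12\mathsf{OPT}$.*

The algorithm has two parts. The first converts an LP solution into a *schedule* in which no probe faces more than two units of competition. The second is a black-box that converts any such schedule into a policy. We begin with the black-box.

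### 3.1 From Schedules to Policies

Give each vertex $v$ the *slots* $(v,1),\ldots,(v,\ell_v)$.

**Definition 1 (Schedule).** An *offer* $i$ consists of an edge $e(i)$, one slot at each endpoint of $e(i)$, and a *size* $y_i>0$. A *schedule* is a sequence of *rounds*. Each round is an explicit probability distribution over finite sequences of offers, called its *versions*. The schedule *realizes* $x$ if the expected total size of the offers of each edge $e$ is $x_e$.

For an offer $i$ that comes before an offer $j$, define

$$\kappa(i,j)=\begin{cases}1&\text{if } i \text{ and } j \text{ have the same edge or share a slot},\\ p_{e(i)}&\text{otherwise, if their edges share a vertex},\\0&\text{otherwise.}\end{cases}$$

This is the probability that carrying out $i$ blocks $j$.

**Definition 2 (Load).** The *load* of an offer $j$ in a version of round $t$ is

$$y_j+\sum_{i\text{ before }j\text{ in this version}}\kappa(i,j)y_i+\sum_{t'<t}\mathbb E\Big[\sum_{i\text{ in round }t'}\kappa(i,j)y_i\Big].$$

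**Algorithm 1 (Black-box).**

1. Process the rounds from last to first. In each round:
   - For each offer $i$ of each version, let $\tilde r_i=r_{e(i)}p_{e(i)}-\sum_j\kappa(i,j)\gamma_j$, summing over the offers already chosen in later rounds.
   - Choose a version that maximizes $\sum_iy_i\tilde r_i$.
   - Going backward through this version, set $\gamma_i=\max\{0,\ \tilde r_i-\sum_j\kappa(i,j)\gamma_j\}$, summing over the later offers of the version.
2. Go through the chosen offers from first to last. *Execute* offer $i$ if $\gamma_i>0$, its edge is unprobed, its endpoints are unmatched, and its slots are unused. Executing an offer means probing its edge and marking its slots as used.

**Lemma 2 (Black-box Guarantee).** *If a schedule realizes $x$ and all loads are at most $L$, then Algorithm 1 is a feasible policy with expected reward at least $\frac1L\sum_er_ep_ex_e$.*

*Proof.* Each probe at $v$ uses a new slot of $v$, so the policy is feasible. Write $i<j$ for the order of the chosen offers, and let $Q_i$ be the probability that $i$ is executed.

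An offer $j$ with $\gamma_j>0$ is executed unless an earlier executed offer has the same edge, shares a slot, or has matched an endpoint. The union bound gives

$$Q_j+\sum_{i<j}\kappa(i,j)Q_i\ge1.$$

If $Q_i>0$, then $\gamma_i>0$ and hence $r_{e(i)}p_{e(i)}=\gamma_i+\sum_{j>i}\kappa(i,j)\gamma_j$. Therefore

$$\mathbb E[\mathsf{ALG}]=\sum_iQ_ir_{e(i)}p_{e(i)}=\sum_j\gamma_j\Big(Q_j+\sum_{i<j}\kappa(i,j)Q_i\Big)\ge\sum_j\gamma_j.$$

Let $\Lambda_j$ be the last term in the load of $j$. Since the schedule realizes $x$, the definition of $\tilde r$ gives

$$\sum_er_ep_ex_e=\sum_t\mathbb E\Big[\sum_{i\text{ in round }t}y_i\tilde r_i\Big]+\sum_j\gamma_j\Lambda_j.$$

Each expectation is at most its value on the chosen version. On that version, $\tilde r_i\le\gamma_i+\sum_j\kappa(i,j)\gamma_j$, where $j$ ranges over the later offers of the version. After this substitution, the coefficient of $\gamma_j$ is exactly the load of $j$. Thus $\sum_er_ep_ex_e\le L\sum_j\gamma_j$. ∎

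It remains to construct a schedule with loads at most 2. Fix a feasible rational solution $x$ of (1). Delete the edges with $x_e=0$; this preserves feasibility, since deleting an edge from a list only increases the other $\rho_f$.

Until the proof of Theorem 1, we assume that **the probabilities $p_e$ are distinct and less than 1**.

### 3.2 Structure at a Single Vertex

Given weights $w_e>0$ on $\delta(v)$, call a list *optimal* if it maximizes $\sum_ew_ep_e\rho_e(\sigma)$. The next lemma is proved in Section 5.

**Lemma 3.** *For each $v$, we can compute in polynomial time weights $w^v_e>0$ and a distribution $\mu_v$, supported on polynomially many optimal lists for these weights, such that $\sigma_v\sim\mu_v$ satisfies $x_e\le\mathbb E[\rho_e(\sigma_v)]$ for all $e\in\delta(v)$.*

We drop the superscript of $w^v$ when $v$ is clear. Let $T_v$ be the random set of edges in $\sigma_v$. Since $x_e>0$, every edge of $\delta(v)$ lies in $T_v$ with positive probability. Call $e$ *sure at $v$* if $\Pr[e\in T_v]=1$.

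The first success on a list can lie in $I\subseteq\delta(v)$ only if some listed edge of $I$ is active. Hence

$$\sum_{f\in I}p_fx_f\le1-\mathbb E\Big[\prod_{f\in T_v\cap I}(1-p_f)\Big].\tag{2}$$

If $e$ immediately precedes $f$ in $\sigma$, swapping them changes the value of $\sigma$ by $\rho_e(\sigma)p_ep_f(w_f-w_e)$. So optimal lists are sorted by nonincreasing weight, and the order within ties does not affect the value. Call the edge set of an optimal list an *optimal set*.

Number the edges of $\delta(v)$ as $1,\ldots,d$ by decreasing weight, breaking ties by increasing probability. The best value obtainable from at most $j$ of the edges $i,\ldots,d$ satisfies

$$F(i,j)=\max\{F(i+1,j),\ p_iw_i+(1-p_i)F(i+1,j-1)\},\tag{3}$$

with $F(d+1,j)=F(i,0)=0$. In Appendix A we use this recursion to prove the following.

**Lemma 4 (Structure of Optimal Sets).**

*(a) Any two optimal sets $T,T'$ and any prefix $I=\{1,\ldots,i\}$ satisfy $\big||T\cap I|-|T'\cap I|\big|\le1$.*

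*(b) If $w_e\ge w_f$, $p_e>p_f$, and $f$ lies in some optimal set, then $e$ lies in every optimal set.*

By part (b), the edges that are not sure at $v$ are numbered in increasing order of probability. The vertices therefore agree on how to order such edges, even though their weights are unrelated.

### 3.3 Ordering the Edges

For $e\in\delta(v)$, let $g_v(e)$ be the edge of smallest probability in $\{f\in\delta(v):w^v_f\le w^v_e\}$. Call $e$ an *anchor at $v$* if $g_v(e)=e$. By Lemma 4(b), an edge that is not an anchor at $v$ is sure at $v$.

Writing $g=g_v(e)$, vertex $v$ proposes for $e$ the *date*

$$d_v(e)=\begin{cases}(p_g,\ w^v_g-w^v_e,\ v)&\text{if }w^v_g<w^v_e,\\(p_g,\ 0,\ 0)&\text{if }g=e,\\(p_g,\ 1,\ v)&\text{if }g\ne e\text{ and }w^v_g=w^v_e.\end{cases}$$

Dates are compared lexicographically. Each edge receives the latest date proposed for it, $d(e)=\max_{v\in e}d_v(e)$. We say that $v$ *owns* $e$ if $d(e)=d_v(e)$.

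The edges with a common date form a round, and the rounds are sorted by date. There are two kinds.

- **Anchor rounds.** Suppose $e$ is an anchor at some endpoint. An endpoint at which it is not an anchor proposes a first coordinate below $p_e$, so $d(e)=(p_e,0,0)$. Then $e$ is alone in its round and is owned by every endpoint at which it is an anchor.
- **Star rounds.** Any other round $B$ has a date whose third coordinate is a vertex $u$, its *center*. The edges of $B$ are owned by $u$ and have the same $w^u_e$ and the same $g_u(e)$. They are sure at all of their endpoints.

**Lemma 5.** *Order $E$ by rounds, in any order within each round, and let $e\in\delta(v)$.*

*(a) The number $N_v(e)$ of edges of $T_v$ that precede $e$ takes at most two values, and these are consecutive.*

*(b) If $v$ owns $e$ and $f\in\delta(v)$ lies in an earlier round, then $w^v_f>w^v_e$ or $f=g_v(e)$.*

*Proof.* (a) The edges that are not sure at $v$ are anchors, so they appear in increasing order of probability. This agrees with their numbering at $v$. The sure edges contribute a constant, so the claim follows from Lemma 4(a).

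(b) We have $d_v(f)\le d(f)<d(e)=d_v(e)$.

Suppose that $w_f<w_e$. Then $p_{g_v(e)}\le p_{g_v(f)}$. In case of equality, the second coordinate of $d_v(e)$ is smaller than that of $d_v(f)$. Either way $d_v(e)<d_v(f)$, a contradiction.

If $w_f=w_e$, then $g_v(f)=g_v(e)$, and $d_v(f)<d_v(e)$ is possible only when $f$ is this edge. ∎

### 3.4 Constructing the Schedule

A version of a round will order the round's edges and replace each edge $e$ by consecutive offers of total size $y_e$.

Fix such an order in each round, and let $e\in\delta(v)$. Let $k=k_v(e)$ be one more than the smallest possible value of $N_v(e)$. By Lemma 5(a), $N_v(e)\in\{k-1,k\}$. We call $(v,k)$ the *low slot* and $(v,k+1)$ the *high slot* of $e$ at $v$.

Draw the edge states independently of $T_v$, and let $C$ be the event that no edge of $T_v$ preceding $e$ is active. Define

$$\begin{aligned}a_v(e)&=\Pr[C],\\ c_v(e)&=\Pr[C,\ e\in T_v,\ N_v(e)=k-1],\\ b_v(e)&=\Pr[C,\ e\in T_v,\ N_v(e)=k].\end{aligned}$$

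These quantities depend only on the set of edges preceding $e$, so the orders chosen in other rounds do not affect them. We have $b_v(e)+c_v(e)\le a_v(e)$, with equality if $e$ is sure at $v$.

Every offer will use the low or the high slot at each endpoint. We impose two rules on every version.

- **(R1)** The offers of $e$ that use the high slot at $v$ have total size at most $b_v(e)$.
- **(R2)** If $e$ is not sure at $v$, the offers of $e$ that use the low slot at $v$ have total size at most $c_v(e)$.

The slots used in this way exist. Indeed, $k\le\ell_v$ because $\Pr[e\in T_v]>0$, and $k+1\le\ell_v$ whenever $b_v(e)>0$.

Let $Z_v(e)$ be the sum of $p_fx_f$ over the edges $f\in\delta(v)$ in earlier rounds. If $v$ is the center of the round of $e$, also add $p_fy_f$ for each $f$ preceding $e$ in that round. Put

$$s_v(e)=1-a_v(e)-Z_v(e),\qquad \alpha_v(e)=s_v(e)+c_v(e).$$

Applying (2) to the edges of earlier rounds shows that

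$$s_v(e)\ge0\quad\text{whenever }v\text{ is not the center of the round of }e.\tag{4}$$

The *room* of an offer of $e$ at $v$ is $\alpha_v(e)$ if it uses the low slot, and $\alpha_v(e)+b_v(e)$ if it uses the high slot. Its *cumulative size* is the total size of the offers of $e$ up to and including it.

**Lemma 6.** *Suppose the schedule realizes $x$ and obeys (R1) and (R2). Then an offer of $e$ with cumulative size $Y$ has load at most*

$$Y+\sum_{v\in e}(1-\text{its room at }v).$$

*Proof.* The offers of $e$ contribute $Y$. An earlier offer of another edge $f$ that meets $e$ has coefficient at most $p_f$, plus $1-p_f$ for each shared slot. The terms $p_f$ contribute at most $\sum_{v\in e}Z_v(e)$, because all edges of a star round contain its center. We bound the remaining terms at each endpoint $v$, for any fixed versions of the earlier rounds. Let $k=k_v(e)$.

Suppose the offer uses the high slot at $v$. An earlier edge $f$ has $k_v(f)\le k$, so it could use $(v,k+1)$ only as its own high slot. By (R1) this requires $b_v(f)>0$, which would make $N_v(e)\ge k+1$ possible. Hence no earlier edge uses this slot. The contribution of $v$ is

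$$Z_v(e)=1-s_v(e)-a_v(e)\le1-\alpha_v(e)-b_v(e).$$

Suppose the offer uses the low slot at $v$, and let $f$ be an earlier edge that uses $(v,k)$. If this is also the low slot of $f$, then $f$ is not sure at $v$, since otherwise $k_v(e)>k_v(f)$. So either (R1) or (R2) applies to $f$. In both cases, the size that $f$ places in this slot is at most

$$\Pr[f\text{ is the }k\text{th edge of }T_v\text{ and the first }k-1\text{ are inactive}],$$

where $T_v$ is read in the order of the schedule. Multiply by $1-p_f$ and sum over the earlier edges $f$. Since $N_v(e)\le k$, the result is at most

$$\Pr[C,\ N_v(e)=k]\le a_v(e)-c_v(e).$$

The contribution of $v$ is therefore at most $Z_v(e)+a_v(e)-c_v(e)=1-\alpha_v(e)$. ∎

Call a round *valid* if it obeys (R1) and (R2), gives each of its edges expected size $x_e$, and gives each offer a cumulative size no greater than the sum of its rooms. If all rounds are valid, Lemma 6 shows that all loads are at most 2.

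**Lemma 7.** *Every anchor round can be made valid.*

*Proof.* Let $e$ be the edge of the round, and let $u$ be any endpoint at which $e$ is an anchor. By Lemma 5(b), all earlier edges at $u$ have larger weight than $e$. They precede $e$ in any optimal list containing both, so

$$x_e\le\mathbb E[\rho_e(\sigma_u)]\le b_u(e)+c_u(e).\tag{5}$$

Use a single version, and view $e$ as the interval $[0,x_e]$. For each endpoint $v$, cut the interval at $\max\{0,x_e-b_v(e)\}$. The part before the cut uses the low slot at $v$, and the part after it uses the high slot. The resulting pieces of positive length, from left to right, are the offers.

Rule (R1) holds by construction. Rule (R2) follows from (5), because $e$ is an anchor wherever it is not sure.

By (5), an offer that is low at $u$ has cumulative size at most $c_u(e)$. An offer that is high at $u$ has cumulative size at most $c_u(e)+b_u(e)$. By (4), this is at most its room at $u$ in each case, and all rooms are nonnegative. ∎

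**Lemma 8.** *Every star round can be made valid.*

*Proof.* Let $B$ be the round, let $u$ be its center, and let $g$ be the common value of $g_u(e)$ for $e\in B$. Then $p_g<p_e$ for all $e\in B$. Let $H$ be the set of edges at $u$ in earlier rounds, and put

$$\pi(\sigma)=\prod_{f\in\sigma\cap H}(1-p_f),\qquad A=\mathbb E[\pi(\sigma_u)].$$

**The versions.** Create one version for each list $\sigma$ in the support of $\mu_u$. It has probability $\mu_u(\sigma)\pi(\sigma)/A$ and orders $B$ as $\sigma$ does. In this version,

$$a_u(e)=A\prod_{f\in B\text{ before }e}(1-p_f).$$

Let $\bar a_e>0$ be the mean of $a_u(e)$ over the versions, and set

$$\xi_e=\max\{0,\ x_e-\bar a_e\},\qquad y_e=\xi_e+a_u(e)\min\{1,\ x_e/\bar a_e\}.$$

Then $y_e$ has mean $x_e$, and $y_e\le a_u(e)+\xi_e$.

**Bounding the excess $\xi_e$.** Obtain $\sigma'$ from $\sigma_u$ by deleting the edges outside $H\cup B$. Then $x_f\le\mathbb E[\rho_f(\sigma')]$ for all $f\in H\cup B$.

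By Lemma 5(b), all edges of $\sigma'$ in $H\setminus\{g\}$ precede $B$. Obtain $\sigma''$ from $\sigma'$ by moving $g$, if it is present, to just before the first edge of $B$. For $e\in B$ we then have

$$\bar a_e=\mathbb E[\rho_e(\sigma'')],\qquad(1-p_e)\rho_e(\sigma')\le\rho_e(\sigma'')\le\rho_e(\sigma'),$$

where the lower bound uses $p_g<p_e$. In particular $\bar a_e\ge(1-p_e)x_e$, so

$$\xi_e\le p_ex_e.\tag{6}$$

The lists $\sigma'$ and $\sigma''$ contain the same edges and have the same total success probability. Therefore

$$\begin{aligned}\sum_{e\in B}p_e\xi_e&\le\sum_{e\in B}p_e\,\mathbb E[\rho_e(\sigma')-\rho_e(\sigma'')]\\&=\sum_{f\in H}p_f\,\mathbb E[\rho_f(\sigma'')-\rho_f(\sigma')]\ \le\ 1-A-\sum_{f\in H}p_fx_f.\end{aligned}$$

In every version $a_u(e)=A-\sum_{f\in B\text{ before }e}p_fa_u(f)$. It follows that

$$s_u(e)=1-A-\sum_{f\in H}p_fx_f-\sum_{f\in B\text{ before }e}p_f\big(y_f-a_u(f)\big)\ \ge\ p_e\xi_e.\tag{7}$$

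**Using the other endpoint.** Fix a version and an edge $e\in B$. Let $v$ be its other endpoint, and omit the argument $e$ from the notation. Apply (2) at $v$ to $e$ together with the edges of earlier rounds. Since $e$ is sure at $v$, we get $Z_v+p_ex_e\le1-(1-p_e)a_v$. With (6), this gives

$$\xi_e\le p_ex_e\le s_v+p_ea_v\le\alpha_v+p_eb_v.$$

Since $\alpha_v\ge0$ and $p_e(1-p_e)\le1/2$, we have $(1-p_e)\xi_e\le\alpha_v+b_v/2$. Combining this with (7) and $a_u=b_u+c_u$,

$$y_e\le a_u+p_e\xi_e+(1-p_e)\xi_e\le\alpha_u+\alpha_v+b_u+b_v/2.\tag{8}$$

**The offers.** Let $\alpha=\alpha_u+\alpha_v\ge0$ and $m=\min\{b_u,b_v/2\}$. Consider the following offers, in order.

| Slot at $u$ | Slot at $v$ | Size | Cumulative size | Sum of rooms |
|---|---|---|---|---|
| low | low | $\alpha$ | $\alpha$ | $\alpha$ |
| low | high | $b_v/2$ | $\alpha+b_v/2$ | $\alpha+b_v$ |
| high | low | $b_u-m$ | $\alpha+b_u+b_v/2-m$ | $\alpha+b_u$ |
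| high | high | $m$ | $\alpha+b_u+b_v/2$ | $\alpha+b_u+b_v$ |

By (8), we can truncate this sequence when its total size reaches $y_e$. Discard the offers of size zero. The third offer survives only if $m=b_v/2$, so every remaining offer has cumulative size at most the sum of its rooms.

The high slots receive at most $b_u$ and $b_v$ respectively, which gives (R1). Rule (R2) is vacuous because $e$ is sure at its endpoints. ∎

*Proof of Theorem 1.* Solve (1) to obtain an optimal $x$. Let $D$ be the product of the denominators of all $p_e$ and $r_e$, and let $D'$ be the denominator of $\mathsf{LP}/2$. Put

$$\varepsilon=\frac1{DD'(1+\mathsf{LP})}.$$

Choose distinct rationals $p'_e\in[p_e/(1+\varepsilon),\,p_e)$ of polynomial bit length. Lowering the probabilities only increases each $\rho_e(\sigma)$, so $x$ is feasible for $p'$.

Applied to $p'$, Lemmas 3–8 give a schedule that realizes $x$ with loads at most 2. It has polynomially many versions, each with at most four offers per edge, and every size is given by an explicit formula in the $\mu_v$. So it can be computed in polynomial time.

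Under the true probabilities, each $\kappa(i,j)$ grows by a factor of at most $1+\varepsilon$. Run Algorithm 1 with the true probabilities. By Lemma 2,

$$\mathbb E[\mathsf{ALG}]\ge\frac{\mathsf{LP}}{2(1+\varepsilon)}>\frac{\mathsf{LP}}2-\frac1{DD'}.$$

The policy is deterministic, so $\mathbb E[\mathsf{ALG}]$ is an integer multiple of $1/D$. Thus $\mathbb E[\mathsf{ALG}]$ and $\mathsf{LP}/2$ are both multiples of $1/(DD')$, which forces $\mathbb E[\mathsf{ALG}]\ge\mathsf{LP}/2$. Lemma 1 completes the proof. ∎

## 4. Result for Hypergraphs

Now let each edge be a set of at most $K$ vertices, where $K\ge2$. A probe uses one unit of patience at every vertex of the edge, and a success matches all of them. The relaxation (1) is defined as before.

**Theorem 2.** *On hypergraphs of rank $K$, there is a deterministic polynomial-time algorithm with $\mathbb E[\mathsf{ALG}]\ge\mathsf{LP}/K\ge\mathsf{OPT}/K$.*

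*Proof.* Pad each edge to size $K$ with new vertices of degree one. This changes neither $\mathsf{OPT}$ nor $\mathsf{LP}$.

Lemmas 1–7 and their proofs do not use the number of endpoints of an edge. In Lemma 8, take $v$ to be any endpoint of $e$ other than the center, and use the low slot at the remaining $K-2$ endpoints. The rooms at those endpoints are nonnegative by (4). Rule (R1) holds there trivially, and (R2) is vacuous because $e$ is sure there.

All rounds are therefore valid, and Lemma 6 bounds every load by $K$. The proof of Theorem 1 now applies with $K$ in place of 2. ∎

### 4.1 Integrality Gap of the LP

When $p_e=r_e=\ell_v=1$, the relaxation (1) is the usual fractional matching LP, so its standard gap examples apply. A triangle has $\mathsf{OPT}/\mathsf{LP}=2/3$. If $K-1$ is a prime power, the projective plane of order $K-1$ has $\mathsf{OPT}=1$ and $\mathsf{LP}=K-1+1/K$. Hence the factor $K$ in Theorem 2 is asymptotically tight relative to (1).

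## 5. Solving the LPs

We use two results from Grötschel et al. (1988, Chapter 6) about rational polyhedra whose vertices or defining inequalities have polynomial bit length.

- Linear optimization and separation are polynomial-time equivalent.
- If an LP with a finite optimum has a polynomial-time separation oracle, then we can also find an optimal dual solution supported on polynomially many inequalities returned by the oracle.

To maximize $\sum_e\theta_ex_e$ over $P_v$, discard the edges with $\theta_e\le0$, set $w_e=\theta_e/p_e$, and solve (3). We can therefore separate over each $P_v$, and hence solve (1), in polynomial time.

*Proof of Lemma 3.* Over distributions $\mu$ on the lists at $v$, maximize $\sum_e\mathbb E_\mu[\rho_e(\sigma)]$ subject to $\mathbb E_\mu[\rho_e(\sigma)]\ge x_e$ for all $e\in\delta(v)$. This LP is feasible by the definition of $P_v$. Its dual is

$$\min\Big\{\nu-\sum_e\lambda_ex_e:\ \lambda\ge0,\ \ \nu\ge\sum_e(1+\lambda_e)\rho_e(\sigma)\text{ for every list }\sigma\Big\}.$$

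Recursion (3) separates the dual constraints. We can thus compute an optimal pair $(\lambda,\nu)$ and an optimal $\mu_v$ of polynomial support. By complementary slackness, every list in this support is optimal for the weights $w^v_e=(1+\lambda_e)/p_e>0$. ∎

## 6. Conclusions

We showed that weighted stochastic matching with timeouts has a 1/2-approximation on general graphs, and a $1/K$-approximation on hypergraphs of rank $K$. These are the ratios that the greedy algorithm guarantees when there are no timeouts. We do not know whether 1/2 can be exceeded for weighted general graphs. The best ratio attainable relative to (1) lies between 1/2 and 2/3.

## Appendix A. Deferred Proofs from Section 3

*Proof of Lemma 1.* Let $x_e$ be the probability that an optimal policy probes $e$. The decision to probe $e$ is independent of its state, so $\mathsf{OPT}=\sum_er_ep_ex_e$.

Fix $v$. Condition on the policy's internal randomness and on the states of all edges outside $\delta(v)$. Let $\sigma$ be the sequence of edges at $v$ that the policy would probe if every edge of $\delta(v)$ were inactive. This is a list at $v$.

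The actual run agrees with this hypothetical run until the first success at $v$, and it probes no edge at $v$ afterward. So $e\in\delta(v)$ is probed with conditional probability $\rho_e(\sigma)$. Averaging shows that $(x_e)_{e\in\delta(v)}\in P_v$. ∎

*Proof of Lemma 4.* A set $T$ of at most $\ell_v$ edges traces a path through (3). The path starts with budget $j=\ell_v$ and takes or skips each edge in turn. Since every $1-p_i$ is positive, $T$ is optimal if and only if each of its decisions attains the maximum.

**Claim.** *If taking edge $i$ is optimal with budget $j\ge1$, then it is the only optimal decision with budget $j+1$.*

For $j\ge0$, let $U^i_j=w_i-F(i+1,j)$. This is positive, because the later edges have weight at most $w_i$ and probability less than 1. For $j\ge1$, let $R^i_j=U^i_j/U^i_{j-1}$. By (3),

$$W^i_j:=w_i-F(i,j)=\min\{U^i_j,\ (1-p_i)U^i_{j-1}\},\qquad W^i_0=U^i_0.\tag{9}$$

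Taking $i$ is optimal exactly when $1-p_i\le R^i_j$, and uniquely so when the inequality is strict. It therefore suffices to show that $(R^i_j)_{j\ge1}$ is nondecreasing and takes the value $1-p_i$ at most once.

We track these sequences as $i$ decreases. For $i=d$, all ratios equal 1. Suppose $R^i$ is nondecreasing. By (9), the sequence of successive ratios of $W=W^i$ is obtained by inserting $1-p_i$ into $R^i$ in sorted position. In particular, $W_{j-1}W_{j+1}\ge W_j^2$.

Now $U^{i-1}=W+\Delta$, where $\Delta=w_{i-1}-w_i\ge0$. Hence

$$U^{i-1}_{j-1}U^{i-1}_{j+1}-(U^{i-1}_j)^2=(W_{j-1}W_{j+1}-W_j^2)+\Delta\,(W_{j-1}+W_{j+1}-2W_j).$$

By the AM–GM inequality, the last bracket is nonnegative, and it vanishes only if $W_{j-1}=W_j=W_{j+1}$. Thus $R^{i-1}$ is nondecreasing, and there are two cases.

- If $\Delta>0$, no value below 1 is repeated in $R^{i-1}$.
- If $\Delta=0$, then $R^{i-1}$ is $R^i$ with $1-p_i$ inserted.

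Consequently, each $R^i$ arises from a sequence with no repeated value below 1 by inserting values $1-p_h$ with $h>i$. The probabilities are distinct, so $1-p_i$ occurs at most once. This proves the claim.

**Part (a).** Follow the paths of $T$ and $T'$ together. Their budgets start equal, and the difference changes by at most one per step. When the difference is one, the claim shows that the path with the larger budget takes the current edge if the other path does. So the difference never reaches two.

**Part (b).** The value of a set $T$, listed by nonincreasing weight, is

$$\int_0^\infty\Big(1-\prod_{h\in T:\,w_h>\theta}(1-p_h)\Big)\,d\theta.$$

Replacing $f$ by $e$ strictly increases this value. So no optimal set contains $f$ without $e$.

Suppose that $T$ and $T'$ are optimal, with $e\notin T$ and $f\in T'$. Then $T$ contains neither edge and $T'$ contains both. Let $\beta$ be the budget of $T$ minus the budget of $T'$. By part (a), $\beta\in\{-1,0,1\}$ throughout.

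The value of $\beta$ increases by one at each of $e$ and $f$. So $\beta\ge0$ just after the first of these edges, and $\beta\le0$ just before the second. At some point between them, $\beta=0$.

Exchange the tails of the two paths at that point. This gives two optimal sets, each containing exactly one of $e$ and $f$. One of them contains $f$ without $e$, a contradiction. ∎
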